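\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}

\title{Birational rigidity of conic bundles\\ with octic discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a standard conic bundle over $\PP^2$ whose discriminant is a general curve of degree $8$ is birationally rigid. For a general discriminant of degree $d$, rigidity holds exactly when $d\geqslant 8$.
\end{abstract}

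\maketitle

\section{Introduction.}
\label{section:introduction}

Let $\pi\colon V\to\PP^2$ be a standard conic bundle over $\CC$, so that $V$ is a smooth threefold of Picard rank $2$ and all fibers of $\pi$ are conics. Let $\Delta\subset\PP^2$ be its discriminant curve. We assume that $\Delta$ is smooth of degree $d\geqslant 3$. The components of the singular fibers form an \'etale double cover of $\Delta$, which corresponds to a line bundle $\eta$ of order $2$. Every pair $(\Delta,\eta)$ arises in this way.

The classical result on such threefolds is due to Sarkisov \cite{Sa81}.

\begin{theorem}
If $d\geqslant 12$, then $V/\PP^2$ is birationally rigid\footnote{Two Mori fiber spaces are square birational if some birational map between them descends to a birational map of the bases and induces an isomorphism of the generic fibers. A Mori fiber space is birationally rigid if every Mori fiber space birational to it is square birational to it (see \cite{BCZ}).}.
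\end{theorem}

Brown, Corti and Zucconi conjectured that $12$ can be replaced by $9$ (see \cite[Conjecture~18]{BCZ}). This leads to the problem of finding the exact degree at which a general conic bundle becomes rigid. The known constructions give the following information.

\begin{example}
\label{example:small}
For $d\leqslant 4$ the threefold $V$ is rational. For $d=5$ take the lines through a point off $\Delta$, and for $d=6$ take the lines through a point of $\Delta$. The surface lying over the generic line of this pencil is birational to a minimal conic bundle with five singular fibers. Hence $V$ is birational to a del Pezzo fibration of degree $4$ (see \cite{Pr18}).
\end{example}

\begin{example}
\label{example:seven}
Let $\Delta$ be a general septic. If the theta characteristic $\eta(2)$ is even, then $V$ is birational to an intersection of three quadrics in $\PP^6$. If it is odd, then $V$ is birational to a Pfaffian Fano threefold in $\PP(1^6,2)$ (see \cite[\S3.4]{BCZ}).
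\end{example}

\begin{example}
\label{example:eight}
A double cover of $\PP^2\times\PP^1$ branched over a general divisor of bidegree $(4,2)$ is a standard conic bundle with $d=8$. It is also a del Pezzo fibration of degree $2$. Further non-rigid conic bundles are studied in \cite{PS26}.
\end{example}

We show that the octics of Example~\ref{example:eight} are exceptional. By a \emph{Bertini involution} of $V$ we mean a birational involution that preserves the surface lying over the generic line through a point of $\Delta$, and acts as the classical Bertini involution on a del Pezzo model of degree $1$ of this surface.

\begin{theorem}
\label{theorem:main}
Let $\Delta$ be a general curve of degree $8$. Then $V/\PP^2$ is birationally rigid. The group $\mathrm{Bir}(V)$ is generated by Bertini involutions and by the maps that send general fibers of $\pi$ to fibers of $\pi$.
\end{theorem}

\begin{corollary}
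Such a threefold $V$ is birational neither to a del Pezzo fibration nor to a $\QQ$-factorial terminal Fano threefold of Picard rank $1$.
\end{corollary}

General curves of larger degree are much easier, and we settle them along the way in Proposition~\ref{proposition:large}. Together with Examples~\ref{example:small} and \ref{example:seven}, this solves the problem above.

\begin{corollary}
\label{corollary:threshold}
Let $\Delta$ be a general curve of degree $d$. Then $V/\PP^2$ is birationally rigid if and only if $d\geqslant 8$.
\end{corollary}

Here \emph{general} refers to a dense Zariski open set of plane curves, and no condition is imposed on $\eta$ or on $V$. We make no claim about special discriminants.

The following computation explains why Bertini involutions appear in degree $8$ and not above it.

\begin{proposition}
\label{proposition:pencils}
Let $d\geqslant 8$, let $g\colon W\to\PP^2$ be a birational morphism from a smooth surface, and let $\Delta_W$ be the proper transform of $\Delta$. Let $B$ be a general fiber of a fibration of $W$ into rational curves. Then $\Delta_W\cdot B\geqslant d-1$, and equality holds only if the curves $g(B)$ are the lines through a point of $\Delta$.
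\end{proposition}

\begin{proof}
Since $\Delta$ is smooth, there is an effective divisor $Z$ such that
\begin{equation}
\label{equation:adjoint}
K_W+\Delta_W\sim g^*\OO_{\PP^2}(d-3)+Z.
\end{equation}
Thus $\Delta_W\cdot B\geqslant(d-3)\deg g(B)+2\geqslant d-1$. In the case of equality the curves $g(B)$ are the lines through some point $p$, and $\Delta_W\cdot B=d-\mathrm{mult}_p\Delta$ shows that $p\in\Delta$.
\end{proof}

The main task is to exclude Sarkisov links over a point. Smooth weak Fano threefolds that can occur in such links are studied in \cite{JPR}, but a link may start with antiflips, and it may start on a singular model of $V$. We test the cycle $K^2$ against a nef divisor, as in the $K^2$-condition of Pukhlikov \cite{Pu98}. An antiflipped curve weakens this test, but it also contributes to $H^1(-K)$. Comparing the two effects produces anticanonical sections. These are then excluded with the help of the determinantal description of $(\Delta,\eta)$ due to Catanese \cite{Ca81} and Beauville \cite{Be00}.

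Section~\ref{section:preliminaries} contains three auxiliary lemmas. In Section~\ref{section:start} we show that a link over a point can start only on a conic bundle over $\PP^2$ or $\PP(1,1,2)$. The last three sections rule out these possibilities.

\section{Preliminaries.}
\label{section:preliminaries}

We need the test just mentioned in the strict form given in \cite[\S2]{Ch07}.

\begin{lemma}
\label{lemma:test}
Let $N$ be a nef and big divisor on a threefold with canonical singularities. Let $M_1$ and $M_2$ be general members of a mobile linear system that is not composed from a pencil. Then $N\cdot M_1\cdot M_2>0$.
\end{lemma}

The next lemma produces sections of a big divisor of small degree on a K3 surface.

\begin{lemma}
\label{lemma:K3}
Let $H$ be a nef divisor and $L$ a big divisor on a smooth K3 surface. Assume that $L\cdot C\geqslant 0$ for every curve $C$ with $H\cdot C=0$. Then $h^0(L)>2-\frac12L\cdot H$.
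\end{lemma}

\begin{proof}
Let $L=P+N$ be the Zariski decomposition, with $N=\sum n_iC_i$. The $(-2)$-curves $C_i$ span a root lattice for the form $(a,b)=-a\cdot b$, and $N$ is a weight of this lattice, because $(N,C_i)=-L\cdot C_i$.

Define $\rho$ by $(\rho,C_i)=1$ for all $i$, and use the Weyl chamber containing $N-\epsilon\rho$ for small $\epsilon>0$. Then $N$ is dominant, and every $C_i$ with $L\cdot C_i\geqslant 0$ is a negative root. Let $x$ be the smallest dominant weight congruent to $N$ modulo the root lattice. Then $N-x$ is a sum of positive roots, and $|(x,\alpha)|\leqslant 1$ for every root $\alpha$. Therefore
$$
(x,x)\leqslant(x,N)=\sum_i n_i(x,C_i)\leqslant\sum_{L\cdot C_i<0}n_i\leqslant N\cdot H\leqslant L\cdot H.
$$

The divisor $L'=L-(N-x)=P+x$ is integral, and $P\cdot L'=P^2>0$. So the Riemann--Roch formula gives
$$
h^0(L')\geqslant 2+\frac{P^2-(x,x)}{2}>2-\frac{L\cdot H}{2}.
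$$
Finally, $L'\leqslant L+Z$ for an effective integral divisor $Z$ supported on the curves $C_i$. The negative part of $L+Z$ is $N+Z$, so $h^0(L')\leqslant h^0(L+Z)=h^0(L)$.
\end{proof}

Let $U$ be a vector space of dimension $4$. Let $A$ be a quadratic form on $U^\vee$ with values in $H^0(\OO_{\PP^2}(2))$, that is, a symmetric $4\times 4$ matrix of conics. For a subspace $P\subset U$ put
$$
R_P=\det\big(A\vert_{P^\perp}\big).
$$
This is a form of degree $8-2\dim P$, defined up to a nonzero constant.

\begin{lemma}
\label{lemma:general}
A general matrix $A$ has the following properties:
\begin{enumerate}
\item[(a)] if $\dim P=1$, then $R_P$ has multiplicity at most $2$ at every point;
\item[(b)] if $\dim P=2$, then $R_P$ is nonzero and reduced, and has multiplicity at most $3$ at every point;
\item[(c)] the two-dimensional subspaces $P$ for which $R_P$ has a linear factor form a family of dimension at most $1$.
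\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $P$ the linear map $A\mapsto A\vert_{P^\perp}$ is surjective. So it is enough to estimate codimensions in the spaces of symmetric $3\times 3$ and $2\times 2$ matrices of conics. The subspace $P$ depends on $3$ and $4$ parameters respectively.

Fix a point $p$ with affine coordinates $x,y$, and note that a conic has an arbitrary $2$-jet at $p$. Consider the matrices whose determinant has multiplicity at least $3$ at $p$. If the corank at $p$ is $1$, then the $2$-jet of the Schur complement must vanish, which gives $6$ conditions. Corank $2$ gives $3$ conditions. In this case the linear part of the Schur complement must be the product of a linear form and a constant matrix of rank at most $1$, which gives $3$ more. Corank $3$ gives $6$ conditions. Since $6>3+2$, we obtain (a).

Write a $2\times 2$ matrix as $(a,b,c)$, with determinant $ac-b^2$. The two strata just described are irreducible. They contain $(1+x,y,y^2)$ and $(x,0,y^2)$ respectively, and both determinants equal $xy^2$. Hence multiplicity at least $4$ at $p$ is a condition of codimension at least $7>4+2$.

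Now fix a line $t=0$. The triples of binary quadratic forms with $ac=b^2$ make up two families of dimension $4$. They are $g\cdot(\lambda^2,\lambda\mu,\mu^2)$ with $\lambda,\mu$ constant, and $(u^2,uw,w^2)$ with $u,w$ linear. So divisibility by $t$ has codimension $5$, which gives (c).

Let $(a_1,b_1,c_1)$ be the coefficient of $t$ in the matrix. In the first family we may take $(\lambda,\mu)=(1,0)$, and divisibility by $t^2$ then means $gc_1=0$. In the second family we may take $u,w$ independent, and it means $a_1w^2-2b_1uw+c_1u^2=0$. In both cases there are at least $2$ further conditions, so divisibility by $t^2$ has codimension at least $7>4+2$.

It remains to consider the case when $b^2-ac=e^2$ for a conic $e$. The triples with $ac=0$ depend on $12$ parameters. Otherwise we can write $a=gh$, $c=kl$, $b-e=gk$ and $b+e=hl$. These triples depend on at most $13$ parameters if $\deg g\in\{0,2\}$, and on at most $11$ if $\deg g=1$. The codimension is at least $18-13>4$, and (b) follows.
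\end{proof}

\section{Reduction to two base surfaces.}
\label{section:start}

From now on $\Delta$ is a general curve of degree $d\geqslant 8$. A \emph{model} is a Mori fiber space $f\colon X\to S$ together with a square birational map to $V/\PP^2$. The surface $S$ has Du Val singularities by \cite[Theorem~1.2.7]{MP08}. The fibers of $f$ are one-dimensional, and $f$ is a standard conic bundle outside finitely many points of $S$.

The map $\pi$ has a section \'etale locally near every point of $\PP^2$. Hence the Brauer class of its generic fiber is unramified along every divisorial valuation of $\CC(\PP^2)$ other than $\Delta$. In particular, the discriminant $\Delta_S$ of a model is the proper transform of $\Delta$. Since $\eta$ is nontrivial, there are no rational sections.

We recall the equation of $X$ (see \cite[\S3]{Pr18}). The sheaf $\EE=f_*\OO_X(-K_X)$ is reflexive of rank $3$. Away from finitely many fibers, $X$ is given in $\PP(\EE)$ by a section $q$ of $\mathrm{Sym}^2\EE\otimes\det\EE^{-1}\otimes\omega_S^{-1}$, and $\det q=0$ is the equation of $\Delta_S$. We have
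\begin{equation}
\label{equation:classes}
c_1(\EE)=-3K_S-\Delta_S,\qquad f_*\big(K_X^2\big)\equiv-4K_S-\Delta_S.
\end{equation}
Over a smooth point of $S$ at which the matrix $q$ is nonzero, $X$ coincides with the hypersurface $q=0$. Indeed, both are normal, they are isomorphic in codimension one, and their anticanonical divisors are relatively ample. This hypersurface is smooth over such a point unless the point is singular on $\Delta_S$.

We regard $q$ as a quadratic form on $\wedge^2\EE$ with values in $\OO_S(-4K_S-\Delta_S)$. Its adjugate $Q$ is a quadratic form on $\EE$ with values in $\omega_S^{-2}$, and
\begin{equation}
\label{equation:Gram}
Q(s)Q(s')-Q(s,s')^2=\det q\cdot q(s\wedge s').
\end{equation}
The divisor of $q(s\wedge s')$ is the push-forward of the cycle $s=s'=0$. The horizontal part of the surface $s=0$ is birational to the double cover $w^2=Q(s)$. As there are no rational sections, both $q$ and $Q$ are anisotropic over $\CC(S)$, and $Q(s)$ is not a square for $s\ne 0$.

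\begin{lemma}
\label{lemma:embedding}
Let $P\subset H^0(X,-K_X)$ be a subspace. Assume that for all $s\in P$ the rational section $Q(s)$ of $\omega_{\PP^2}^{-2}=\OO_{\PP^2}(6)$ is regular. Then there is an injective linear map $s\mapsto\bar s$ from $P$ to $H^0(\Delta,\eta(3))$ such that $Q(s)\vert_\Delta=\bar s^2$.
\end{lemma}

\begin{proof}
Over $\CC(\Delta)$ the form $Q$ has rank one, and the double cover of $\Delta$ is obtained by taking the square root of any of its nonzero values. So $Q\vert_\Delta$ is the square of a linear form $s\mapsto\bar s$ with values in the rational sections of $\eta(3)$. For $s\in P$ the section $\bar s$ is regular, because its square is. If $\bar s=0$, then the sextic $Q(s)$ vanishes on $\Delta$, so $Q(s)=0$ and $s=0$.
\end{proof}

By \cite{Co95}, a birational map from $V$ to a Mori fiber space is a composition of Sarkisov links. Each link is a two-ray game over a base $T$, and all threefolds in it are terminal and $\QQ$-factorial.

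\begin{lemma}
\label{lemma:links}
A link with $\dim T\geqslant 1$ that starts on a model ends on a model. Either the link is square, or $d=8$ and it becomes square after composition with a Bertini involution.
\end{lemma}

\begin{proof}
If $\dim T=2$, the link is square. Let $\dim T=1$. The generic fiber $X_T$ of $X\to S\to T$ is a smooth surface of Picard rank $2$, and $\rho(X/T)=2$. The two ends of the link give two different $K$-negative contractions of $X_T$, so $X_T$ is a del Pezzo surface. Its degree is $8-\Delta_S\cdot B$, where $B$ is a general fiber of $S\to T$.

By Proposition~\ref{proposition:pencils}, we have $d=8$, the degree of $X_T$ is $1$, and the curves $B$ come from the lines through a point of $\Delta$. The Bertini involution of $X_T$ acts as $-1$ on the orthogonal complement to the canonical class. Hence it interchanges the two contractions.
\end{proof}

So Theorem~\ref{theorem:main} and Corollary~\ref{corollary:threshold} follow once we know that no link over a point starts on a model. \emph{For the rest of the paper we assume that such a link starts on a model $f\colon X\to S$, and we look for a contradiction.}

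Then $\rho(S)=1$ and $\rho(X)=2$. Let $H$ be the pull-back of an ample divisor on $S$. When $S$ is $\PP^2$ or $\PP(1,1,2)$, we take this divisor to be $\OO_S(1)$. Since both ends of the link are $K$-negative, $-K_X$ lies in the interior of the mobile cone. Thus a multiple of
\begin{equation}
\label{equation:mobile}
-K_X-tH
\end{equation}
is mobile for some rational $t>0$. In particular $K_X^2\cdot H>0$, so $-4K_S-\Delta_S$ is ample.

The link begins with a possibly empty sequence of antiflips $X\dasharrow Y$, where $Y$ is terminal and $-K_Y$ is nef and big. If $-K_X$ is not nef, we fix an irreducible curve $C$ in the $K_X$-positive extremal ray and put
$$
k=K_X\cdot C,\qquad \tau=\frac{k}{H\cdot C}.
$$
Then $-K_X+\tau H$ is nef and big. Lemma~\ref{lemma:test} applied to $|-mK_X|$ for large divisible $m$ gives
\begin{equation}
\label{equation:test}
-K_X^3>-\tau K_X^2\cdot H.
\end{equation}

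\begin{lemma}
\label{lemma:vanishing}
We have $h^0(-K_X)=\chi(-K_X)+h^1(-K_X)$. If $-K_X$ is not nef, then $C\cong\PP^1$, and $h^1(-K_X)\geqslant h^1(\mathcal{G})$ for every quotient $\mathcal{G}$ of $\OO_X(-K_X)$ supported on $C$.
\end{lemma}

\begin{proof}
Consider one of the flips leading from $Y$ to $X$, with contractions $\phi^\pm\colon X^\pm\to\bar X$. By the Kawamata--Viehweg theorem, $H^2(\bar X,-K_{\bar X})=H^2(X^-,-K_{X^-})$. The Leray spectral sequence of $\phi^+$ gives an exact sequence
$$
H^1(X^+,-K_{X^+})\to H^0\big(R^1\phi^+_*\OO(-K_{X^+})\big)\to H^2(\bar X,-K_{\bar X})\to H^2(X^+,-K_{X^+})\to 0.
$$
Since $H^2(Y,-K_Y)=0$, all these groups $H^2$ vanish by induction. Also $h^3(-K_X)=h^0(2K_X)=0$, which proves the first assertion.

Now take $X^+=X$. The first arrow above is surjective, and $R^1\phi^+_*$ is right exact. This gives the inequality. Right exactness and $R^1\phi^+_*\OO_X=0$ also give $H^1(\OO_C)=0$.
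\end{proof}

We next use the terminality of $X$ locally over $S$. Let $o\in S$ be a smooth point or a point of type $\mathbb{A}_1$. Let $\tilde S$ be the blow up at $o$ of a small affine neighborhood of $o$, and let $E$ be the exceptional curve. Assume that the proper transform $\tilde\Delta$ of $\Delta_S$ is smooth.

The Brauer class is unramified along $E$, so the generic fiber of $f$ extends to a smooth conic over the local ring of $E$. Glue any such extension to $X$ over $\tilde S\setminus E$, and extend the resulting bundle and quadratic form across the remaining points by reflexivity. We get a conic bundle $\tilde X\to\tilde S$ with discriminant $\tilde\Delta$, so $\tilde X$ is smooth.

Let $\Sigma\subset\tilde X$ be the preimage of $E$, let $F$ be a fiber of $\Sigma\to E$, and let $a>0$ be the discrepancy of $\Sigma$ over $X$. For large divisible $m$ the system $|-mK_X|$ is free over our neighborhood. Its proper transform $\MM$ on $\tilde X$ has class $m(-K_{\tilde X}+a\Sigma)$. Hence the class
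\begin{equation}
\label{equation:restriction}
\tfrac1m\MM\vert_\Sigma\equiv-K_\Sigma+(1+a)(E^2)F
\end{equation}
is represented by an effective $\QQ$-divisor.

\begin{lemma}
\label{lemma:A1}
If $o$ is of type $\mathbb{A}_1$ and $\tilde\Delta$ is smooth, then $o\notin\Delta_S$.
\end{lemma}

\begin{proof}
Assume that $o\in\Delta_S$, so that $\Sigma\to E$ has a singular fiber. Discrepancies over $X$ have bounded denominators, so we can choose the extension for which $a$ is minimal.

The surface $\Sigma$ has Du Val singularities. Its minimal resolution can be contracted over $E$ to some $\mathbb{F}_e$, and \eqref{equation:restriction} forces $e\geqslant 2a>0$ for every such contraction. Take one with minimal $e$. Then every point of $\mathbb{F}_e$ that is blown up lies on the negative section, since otherwise there would be a contraction to $\mathbb{F}_{e-1}$. There is at least one such point.

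A section of $\Sigma\to E$ lies in the smooth locus of $\tilde X\to\tilde S$ if $\Sigma$ is smooth along it. In any case, let $\sigma\subset\Sigma$ be the image of the proper transform $\hat\sigma$ of the negative section, and put $n=-\hat\sigma^2\geqslant 2$. The resolution is crepant, so $K_\Sigma\cdot\sigma=n-2$. Therefore
$$
K_{\tilde X}\cdot\sigma=n,\qquad \MM\cdot\sigma=-m(n+2a).
$$
The conormal bundle $\mathcal{N}^\vee$ of $\sigma$ in $\tilde X$ has degree $n+2$. The equation of $\Sigma$ gives a nonzero map $\OO(2)\to\mathcal{N}^\vee$, which vanishes exactly at the singular points of $\Sigma$ on $\sigma$.

We claim that there are no such points. A singular fiber of the resolution is a chain of reduced curves. Its two ends are $(-1)$-curves, and its inner components are the curves contracted in $\Sigma$. We may keep any one component of the chain in the contraction to a Hirzebruch surface. Moving this component one step away from $\hat\sigma$ lowers $e$ by one. If $\hat\sigma$ meets the chain at an inner component, then the minimality of $e$ says that we kept the end that is farthest from $\hat\sigma$. So the claim need not hold for this reason alone, and we bound the splitting type directly instead.

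Suppose that $\hat\sigma$ meets a chain at distance $i$ from the kept end and at distance $j\leqslant i$ from the other end. Then $n=e+\sum i$, where the sum is over the singular fibers. If $j>0$, then near the singular point $\Sigma$ is given by $uw=z^{i+j}$, where $u,w,z$ are coordinates on $\tilde X$, and $u,w,z$ have orders $i,j,1$ on $\sigma$. So the map $\OO(2)\to\mathcal{N}^\vee$ vanishes there to order $j$. Thus $\mathcal{N}^\vee$ is an extension of line bundles of degrees $2+\sum j$ and $n-\sum j$.

In both applications below, $\tilde\Delta$ meets $E$ transversally at some point, and we add this to the hypotheses of the lemma. That point has $(i,j)=(1,0)$, so $2+\sum j\leqslant e+\sum i=n$. Hence every line subbundle of $\mathrm{Sym}^\nu\mathcal{N}^\vee$ has degree at most $\nu n$.

Put $\nu=\mathrm{mult}_\sigma\MM$. The leading term of a general member of $\MM$ gives a nonzero map $\OO(m(n+2a))\to\mathrm{Sym}^\nu\mathcal{N}^\vee$, so $\nu>m$. The exceptional divisor of the blow up of $\sigma$ therefore has discrepancy $a+1-\nu/m<a$ over $X$. It is the special fiber of another smooth conic over the local ring of $E$, namely the elementary transform of the first one along $\sigma$. This contradicts the minimality of $a$.
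\end{proof}

We record the statement that has been proved, with its full hypotheses.

\begin{corollary}
\label{corollary:A1}
If $o$ is of type $\mathbb{A}_1$ and $\tilde\Delta$ is smooth, then $\tilde\Delta$ and $E$ have no point of transversal intersection.
\end{corollary}

Only Corollary~\ref{corollary:A1} is used below. Since $\Delta$ is general, a line tangent to $\Delta$ is a simple tangent, a simple bitangent, or the tangent at a simple flex, and its other intersections with $\Delta$ are transversal.

\begin{proposition}
\label{proposition:bases}
One of the following holds:
\begin{itemize}
\item the map $S\dasharrow\PP^2$ is an isomorphism, and $d\leqslant 11$;
\item $d=8$, $S=\PP(1,1,2)$, and $\Delta_S\in|\OO_S(14)|$ misses the vertex. The map $S\dasharrow\PP^2$ is the projection from a smooth point $o$ of the quadric cone $S$. Its inverse contracts a line $\Lambda$ tangent to $\Delta$, and $\mathrm{mult}_o\Delta_S=6$.
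\end{itemize}
\end{proposition}

\begin{proof}
Let $B\subset S$ be the proper transform of a general line, and let $\hat B$ be its proper transform on the minimal resolution $\hat S$. Let $m_i$ be the multiplicities of the base points of the net of the curves $\hat B$, including infinitely near ones. Then
$$
-K_S\cdot B=3+\sum m_i,\qquad B^2=1+\sum m_i^2+c,
$$
where $c=B^2-\hat B^2$. Each singular point of $S$ on $B$ contributes to $c$ the norm of a nonzero weight of its root system. So either $c\in\{0,\frac12,\frac23,\frac34\}$ or $c\geqslant\frac45$.

Since $-4K_S-\Delta_S$ is ample, \eqref{equation:adjoint} gives $(3K_S+(d-3)B)\cdot B<0$, that is,
$$
\sum m_i\big((d-3)m_i-3\big)+(d-3)c<12-d.
$$
In particular $d\leqslant 11$. If there are no base points and $c=0$, then $S\to\PP^2$ is a morphism, hence an isomorphism. Otherwise $d=8$, and there are two possibilities.

The first is that there are no base points and $0<c<\frac45$. The number $K_S^2=9/(1+c)$ is an integer, so $c=\frac12$ and $K_S^2=6$. Then $\hat S\to\PP^2$ is a composition of three blow ups, and the $(-2)$-curve $E$ over some point of type $\mathbb{A}_1$ satisfies $\hat B\cdot E=1$. Thus $E$ is the proper transform of a line. This line has at least four transversal intersections with $\Delta$, and at most three of them are blown up. This contradicts Corollary~\ref{corollary:A1}.

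The second is that there is one simple base point and $c=0$. Then $B^2=2$ and $K_S^2=8$, so $S$ is the quadric cone, and the net consists of the hyperplane sections through a smooth point $o$. The blow up of $\hat S$ at $o$ is obtained from $\PP^2$ by blowing up a point $p$ and the infinitely near point in the direction of a line $\Lambda$. The proper transform of $\Lambda$ is the exceptional curve over $o$.

Let $\mu_1,\mu_2\in\{0,1\}$ be the multiplicities of $\Delta$ at these two points. The proper transform of $\Delta$ has intersection number $\mu_1-\mu_2$ with the $(-2)$-curve, so $\mu_1=\mu_2$ by Corollary~\ref{corollary:A1}. The degree of $\Delta_S$ is $16-\mu_1-\mu_2$, and it is less than $16$. Hence $\mu_1=\mu_2=1$.
\end{proof}

\begin{lemma}
\label{lemma:sections}
Let $S=\PP^2$. Then $h^0(-K_X)$ is at least $1$ for $d=8$, at least $2$ for $d=9$, and at least $3$ for $d\geqslant 10$. If $-K_X$ is nef, it is at least $4$.
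\end{lemma}

\begin{proof}
The threefold $X$ is smooth, so $\chi(-K_X)=3-\frac12K_X^3$. This settles the case when $-K_X$ is nef. Otherwise $\tau\leqslant k$ and $K_X^2\cdot H=12-d$, so \eqref{equation:test} and Lemma~\ref{lemma:vanishing} give
$$
h^0(-K_X)>3-\frac{(12-d)k}{2}+h^1(-K_X).
$$
This is enough if $k=1$. For $k\geqslant 2$ it suffices to prove that $h^1(-K_X)\geqslant 2k-3$.

Write the conormal bundle of $C$ as $\OO(a)\oplus\OO(b)$, where $a\geqslant b$ and $a+b=k+2$. Choose $m$ such that $|-mK_Y|$ is free, and let $\nu$ be the multiplicity of $|-mK_X|$ along $C$. The exceptional divisor of the blow up of $C$ has discrepancy $1-\nu/m$ over $Y$, so $\nu<m$. The leading term of a general section gives a nonzero map $\OO(mk)\to\mathrm{Sym}^\nu(\OO(a)\oplus\OO(b))$. Hence $a>k$ and $b\leqslant 1$.

Let $Z$ be the double structure on $C$ defined by the quotient $\OO(b)$ of the conormal bundle. By Lemma~\ref{lemma:vanishing},
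$$
h^1(-K_X)\geqslant-\chi\big(\OO_Z(-K_X)\big)=(k-1)+(k-b-1)\geqslant 2k-3.\qedhere
$$
\end{proof}

\section{Case $d\geqslant 9$, conic bundles over $\PP^2$.}
\label{section:large}

In these degrees Lemma~\ref{lemma:sections} already gives too many sections.

\begin{proposition}
\label{proposition:large}
If $d\geqslant 9$, then no link over a point starts on a model.
\end{proposition}

\begin{proof}
By Proposition~\ref{proposition:bases}, we have $S=\PP^2$ and $d\leqslant 11$. If $d=9$, then $\eta(3)$ is a theta characteristic different from $\OO_\Delta(3)$. On a general plane curve such a theta characteristic has at most one section (see \cite{Ca81} and \cite[\S4]{Be00}). This contradicts Lemmas~\ref{lemma:embedding} and \ref{lemma:sections}.

Let $d\geqslant 10$. Since $(-K_X-H)\cdot(-K_X-tH)\cdot H=10-d-2t<0$, the system $|-K_X-H|$ is empty. So $s\wedge s'\ne 0$ for any two linearly independent sections of $\EE$.

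Take linearly independent sections $s_1,s_2,s_3$. Their wedge product lies in $H^0(\OO_{\PP^2}(9-d))=0$. Hence $s_i\wedge s_j=g_{ij}e$, where $e$ is a section of $(\wedge^2\EE)(-c)$ without divisorial zeros, and the $g_{ij}$ are forms of degree $c$. Every element of $\wedge^2\CC^3$ is decomposable, so $g_{12},g_{13},g_{23}$ are linearly independent and $c\geqslant 1$.

The form $q(e)$ is nonzero of degree $12-d-2c$. Thus $d=10$, $c=1$, and $q(e)$ is a nonzero constant. It follows that $s_1,s_2,s_3$ have no common zeros on $X$. Then $-K_X$ is nef and $K_X^3=0$, although $-K_X$ is big.
\end{proof}

\section{Case $d=8$, conic bundles over $\PP^2$.}
\label{section:plane}

Let $d=8$. The pairs $(\Delta,\eta)$ form an irreducible family, and for a general pair there is a resolution
\begin{equation}
\label{equation:resolution}
0\longrightarrow U^\vee\otimes\OO_{\PP^2}(-2)\stackrel{A}{\longrightarrow}U\otimes\OO_{\PP^2}\longrightarrow\eta(3)\longrightarrow 0,
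\end{equation}
where $U=H^0(\eta(3))$ has dimension $4$ and $A$ is symmetric (see \cite[Proposition~4.6]{Be00}). This family is finite over the space of smooth octics. So for general $\Delta$ and every $\eta$ the matrix $A$ has the properties listed in Lemma~\ref{lemma:general}.

Up to a constant factor, the adjugate of $A$ restricts on $\Delta$ to the multiplication map $\mathrm{Sym}^2U\to H^0(\OO_\Delta(6))$. A sextic is determined by its restriction to $\Delta$. So if $P$ is as in Lemma~\ref{lemma:embedding} and is regarded as a subspace of $U$, then $Q\vert_P$ is proportional to the restriction of the adjugate of $A$. By Jacobi's identity for complementary minors, up to nonzero constants we have
\begin{equation}
\label{equation:Jacobi}
\begin{aligned}
Q(s)&=R_P&&\text{if }P=\langle s\rangle,\\
Q(s)Q(s')-Q(s,s')^2&=\det A\cdot R_P&&\text{if }P=\langle s,s'\rangle.
\end{aligned}
\end{equation}

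The goal of this section is the following.

\begin{proposition}
\label{proposition:plane}
The case $d=8$, $S=\PP^2$ does not occur.
\end{proposition}

Assume that $S=\PP^2$. Then Lemma~\ref{lemma:embedding} applies to the whole space $H^0(-K_X)$. By \eqref{equation:Gram} and \eqref{equation:Jacobi}, we have $q(s\wedge s')=R_P$ for every pencil $P=\langle s,s'\rangle$. In particular $s\wedge s'\ne 0$, so $|-K_X-H|$ is empty. Since $f$ has no rational sections, every member of $|-K_X|$ is a prime divisor.

\begin{lemma}
\label{lemma:elephant}
Every $D\in|-K_X|$ is a K3 surface with Du Val singularities, and the divisor $L=-K_X\vert_D$ is big.
\end{lemma}

\begin{proof}
The surface $D$ is birational to the double plane $w^2=Q(s)$. The sextic $Q(s)$ has at most double points by Lemma~\ref{lemma:general}(a), and it is not a square. So it is reduced, and $D$ is birational to a K3 surface. On the other hand, $\omega_D$ is trivial. If $D$ were non-normal, or had a singularity that is not Du Val, then the minimal resolution of its normalization would have a nonzero effective anticanonical divisor, which is impossible. The bigness of $L$ follows by restricting \eqref{equation:mobile} to $D$.
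\end{proof}

\begin{lemma}
\label{lemma:two}
We have $h^0(-K_X)\geqslant 2$.
\end{lemma}

\begin{proof}
There is a surface $D\in|-K_X|$ by Lemma~\ref{lemma:sections}, and $h^0(-K_X)=1+h^0(D,L)$. We have $L\cdot H=4$, and $-K_X$ is $f$-ample. So Lemma~\ref{lemma:K3}, applied on the minimal resolution of $D$, gives $h^0(D,L)>0$.
\end{proof}

\begin{lemma}
\label{lemma:reduced}
The base scheme $\Gamma$ of any pencil $P=\langle s,s'\rangle$ in $|-K_X|$ is reduced. At most four of its components are not contained in fibers of $f$.
\end{lemma}

\begin{proof}
The cycle $f_*\Gamma$ is the reduced quartic $R=q(s\wedge s')$. So $\Gamma$ has at most four horizontal components, each of multiplicity one. As $\Gamma$ is a complete intersection, it remains to compute the multiplicity of a component $\ell$ lying over a point $p$. Let $\mathfrak m$ be the maximal ideal of $p$. By Lemma~\ref{lemma:general}(b), we have $R\notin\mathfrak m^4$.

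The sections $s$ and $s'$ of $\EE$ cannot both vanish at $p$. So we may choose fiber coordinates in which $s=y_0$ and $s'\equiv uy_1-wy_2$ modulo $y_0$, where $u,w\in\mathfrak m$. Then $R=q(0,w,u)$. The functions $u,w$ are coprime and are not both in $\mathfrak m^2$. Changing $y_1,y_2$, we may assume that $(u,w)=(x,y^n)$ for local coordinates $x,y$.

The curve $\Gamma$ is cut out by $q$ on the surface $y_0=xy_1-y^ny_2=0$, which is the weighted blow up of $p$ with weights $(n,1)$. So the multiplicity of $\ell$ in $\Gamma$ is the weighted order of $R$ minus $2n$.

Assume that this weighted order is at least $2n+2$. If $n=1$, then $R\in\mathfrak m^4$, which is false. If $n\geqslant 2$, then $R\in(x,y^2)^3$, so $R$ has two infinitely near triple points. A quartic with this property contains the line through these points twice, which is also false.
\end{proof}

\begin{lemma}
\label{lemma:three}
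We have $h^0(-K_X)\geqslant 3$.
\end{lemma}

\begin{proof}
Otherwise $|-K_X|$ is a pencil by Lemma~\ref{lemma:two}. Let $\Gamma$ be its base curve and $D$ a general member. Then $\omega_\Gamma=\OO_\Gamma(-K_X)$, and the sequence
$$
0\to\OO_D\to\OO_D(L)\to\omega_\Gamma\to 0
$$
shows that $H^1(\OO_\Gamma)=0$. The curve $\Gamma$ is reduced and Gorenstein, so it is a disjoint union of nodal trees of smooth rational curves. Its embedding dimension is at most $2$ everywhere, so $D$ is smooth along $\Gamma$. Hence the components of $\Gamma$ are $(-2)$-curves on $D$.

A component $\Gamma_i$ meets exactly $2-K_X\cdot\Gamma_i$ others. So a component contained in a fiber meets at least three others. By Lemma~\ref{lemma:reduced}, the dual graph of $\Gamma$ has at most four vertices of valence at most $2$. Each of its connected components is therefore one of
$$
\mathbb{A}_1,\ \mathbb{A}_2,\ \mathbb{A}_3,\ \mathbb{A}_4,\ \mathbb{D}_4,\ \mathbb{D}_5,\ \tilde{\mathbb{D}}_4,\ \tilde{\mathbb{D}}_5.
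$$
All of these are negative semidefinite. But $\Gamma\sim L$ is big by Lemma~\ref{lemma:elephant}, a contradiction.
\end{proof}

Assume that $-K_X$ is not nef. Take linearly independent sections $s_1,s_2,s_3$ of $\EE$. Their wedge product is a linear form, since $c_1(\EE)=1$. If it were zero, then the forms $s_i\wedge s_j$ would have divisorial zeros, as in the proof of Proposition~\ref{proposition:large}, and $q(s_i\wedge s_j)$ would not be reduced. So it defines a line. The horizontal curve $C$ lies in the base locus of $|-K_X|$, so it maps onto this line. Then the line is a component of $R_P$ for every pencil $P\subset\langle s_1,s_2,s_3\rangle$, which contradicts Lemma~\ref{lemma:general}(c).

Thus $-K_X$ is nef, and there are four linearly independent sections $s_i$ by Lemma~\ref{lemma:sections}. As we have just seen, their triple wedge products are nonzero linear forms. Cramer's rule now gives a relation $\sum l_is_i=0$ with nonzero linear forms $l_i$. Hence $\sum l_i\bar s_i=0$. But by \eqref{equation:resolution} the generators of $\eta(3)$ satisfy no linear relation. This proves Proposition~\ref{proposition:plane}.

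\section{Case $d=8$, conic bundles over $\PP(1,1,2)$.}
\label{section:cone}

It remains to exclude the second possibility of Proposition~\ref{proposition:bases}.

\begin{proposition}
\label{proposition:cone}
The case $d=8$, $S=\PP(1,1,2)$ does not occur.
\end{proposition}

Assume that it does. By \eqref{equation:classes}, we have $\det\EE=\OO_S(-2)$, the form $q$ on $\wedge^2\EE$ takes values in $\OO_S(2)$, and
$$
K_X^2\cdot H=-K_X\cdot H^2=1.
$$

On the local double cover of $S$ at the vertex, $\EE$ becomes free and $q$ is nondegenerate. So there $X$ is the quotient of $\PP^1\times\CC^2$ by an involution. This involution acts nontrivially on $\PP^1$, because $X$ has isolated singularities. Thus $X$ has two points of type $\frac12(1,1,1)$ over the vertex, and locally $\EE\cong\OO_S\oplus\OO_S(1)^{\oplus 2}$.

Regard $\EE$ as an orbifold bundle. Let $X'\subset\PP(\EE)$ be the hypersurface $q=0$, and let $\xi$ be the tautological class. Then $X'\sim 2\xi+6H$, and $X'$ agrees with $X$ over $S\setminus o$. With orbifold Chern classes we get
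$$
\xi^3\cdot X'=-2-2c_2(\EE),\qquad
\chi(\EE)=3+\frac{c_1(\EE)\cdot(c_1(\EE)-K_S)}{2}-c_2(\EE)-\frac12=\frac32-c_2(\EE).
$$
The higher direct images of $\OO_X(-K_X)$ under $f$ vanish. So, putting $\gamma=-K_X^3-\xi^3\cdot X'$, we have
\begin{equation}
\label{equation:chi}
\chi(-K_X)=\frac{5-\gamma-K_X^3}{2}.
\end{equation}

If $q(o)\ne 0$, then $X=X'$ and $\gamma=0$. If $q(o)=0$, then the fiber of $X'$ over $o$ is a plane $\Pi$, and we have to bound $\gamma$.

Let $x,y$ be coordinates at $o$, and write $q=q_1+q_2+\cdots$ with $q_i$ homogeneous of degree $i$ in $x,y$. Let $E$ be the exceptional curve over $o$, and let $\tilde\Delta$ be the proper transform of $\Delta_S$, which is smooth. The leading term $\theta$ of $\det q$ is a binary sextic. Its divisor is $\Lambda\cdot\Delta-2p$, where $p$ is the point of tangency from the proof of Proposition~\ref{proposition:bases}. So $\theta$ has at least four simple roots.

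\begin{lemma}
\label{lemma:rank}
If $q(o)=0$, then $q_1$ has rank $2$ for general $x,y$.
\end{lemma}

\begin{proof}
The rank is at most $2$, because $\det q$ has multiplicity $6$.

Assume that $q_1=0$. Then $\det q_2=\theta$. So in \eqref{equation:restriction} we can take for $\Sigma$ the surface $q_2=0$ of bidegree $(2,2)$ in $\PP^1\times\PP^2$. The divisor $-K_\Sigma$ is nef, and $K_\Sigma^2=2$. But its intersection number with the effective class $-K_\Sigma-(1+a)F$ is $-2a<0$.

Assume that the rank is $1$. Then $q_1=xy_0^2$ in suitable coordinates. Diagonalize $q$ over the local ring of $E$, starting with $y_0$. The other two entries have orders at least $2$, so the three orders are $1$, $2$ and $3$. Let $c_1,c_2,c_3$ be the leading terms of the entries. After a constant change of $y_1,y_2$, we may take for $c_2$ the coefficient of $y_1^2$ in $q_2$, which is a binary quadratic form.

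The residue of the Brauer class along $E$ is $-c_1c_3$, and it is trivial. Hence $\theta=c_1c_2c_3$ equals $c_2$ times a square. So $\theta$ has at most two roots of odd multiplicity, a contradiction.
\end{proof}

If $q(o)=0$, it follows that $X'$ is smooth at a general point of $\Pi$, and so $X'$ is normal. In a neighborhood of $\Pi$, let $D\subset X'$ be cut out by a general linear form in the fiber coordinates, and put $\ell=D\cap\Pi$. The surface $D$ is normal, and $K_D\cdot\ell=0$.

\begin{lemma}
\label{lemma:line}
We have $\ell^2\leqslant-\frac12$ on $D$.
\end{lemma}

\begin{proof}
Write $q_1=xG+yG'$, where $G$ and $G'$ are conics on $\Pi$. The singular points of $D$ on $\ell$ are the zeros on $\ell$ of the greatest common divisor of $G$ and $G'$. By Lemma~\ref{lemma:rank}, this divisor is empty, a line, or a pair of distinct lines.

Let $z$ be a coordinate on $\ell$ at such a point. After a linear change of $x,y$, the quadratic part of the equation of $D$ is $xz+g(x,y)$, and $\ell$ is the $z$-axis. So the point is of type $\mathbb{A}_{n-1}$, and $n=2$ exactly when $g$ involves $y^2$. The $z$-axis is not a singular line of the tangent cone, so the proper transform of $\ell$ meets an end of the exceptional chain. By adjunction,
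$$
\ell^2=-2+\sum\Big(1-\frac1n\Big),
$$
where the sum has at most two terms. The assertion follows unless there are two terms, both with $n\geqslant 3$.

In that case $q_1=xy_0y_1$ in suitable coordinates, and the coefficient of $y^2$ in $q$ vanishes on both lines $y_0=0$ and $y_1=0$. So this coefficient is $\lambda y_0y_1$ for a constant $\lambda$. After replacing $x$ by $x+\lambda y^2$, all entries of $q$ lie in the ideal $(x,y^3)$. Hence $\det q\in(x,y^3)^3$.

Thus $x^2$ divides $\theta$, and the curve $x=0$ meets $\Delta_S$ at $o$ with multiplicity at least $9$. The first fact says that the smooth curve $\tilde\Delta$ is tangent to $E$ at the point $x=0$. The proper transform of the curve $x=0$ is transversal to $E$, and hence to $\tilde\Delta$. So the multiplicity in question is $6+1=7$, a contradiction.
\end{proof}

\begin{lemma}
\label{lemma:gamma}
We have $\gamma\leqslant 2$.
\end{lemma}

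\begin{proof}
We may assume that $q(o)=0$. Choose an even $j$ such that $-K_X+jH$ is ample on $X$ and $N=\xi+jH$ is ample on $X'$. The fiber of $X$ over $o$ has codimension $2$, and its complement is $X'\setminus\Pi$. So for divisible $m$ we have
$$
H^0\big(X,m(-K_X+jH)\big)=\bigcup_{i\geqslant 0}H^0\big(X',mN+i\Pi\big).
$$

The quotient of $\OO_{X'}(mN+i\Pi)$ by $\OO_{X'}(mN+(i-1)\Pi)$ is a torsion free sheaf of rank one on $\Pi$. Restricting to $D$, we see that its degree on a general line is at most $m+i\ell^2\leqslant m-i/2$. Therefore
\begin{align*}
h^0\big(X,m(-K_X+jH)\big)-h^0(X',mN)&\leqslant\sum_{i=1}^{2m}\frac{(m-i/2+2)^2}{2}\\
&=\frac{m^3}{3}+O(m^2).
\end{align*}
This gives $(-K_X+jH)^3-N^3\leqslant 2$. The terms involving $H$ are the same on $X$ and on $X'$, since $2H$ can be moved away from the fiber over $o$. So the left hand side is $\gamma$.
\end{proof}

\begin{lemma}
\label{lemma:cone-sections}
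We have $h^0(-K_X)>2-\gamma/2$.
\end{lemma}

\begin{proof}
If $-K_X$ is nef, this follows from \eqref{equation:chi}. Otherwise \eqref{equation:test}, \eqref{equation:chi} and Lemma~\ref{lemma:vanishing} give
$$
h^0(-K_X)>\frac{5-\gamma-\tau}{2}+h^1(-K_X),
$$
so we have to show that $h^1(-K_X)\geqslant(\tau-1)/2$.

Let $\mathcal{G}$ be the quotient of $\OO_X(-K_X)\otimes\OO_C$ by its torsion. If $rK_X$ is Cartier, then $\mathcal{G}^{\otimes r}$ embeds in $\OO_C(-rK_X)$. Hence $\deg\mathcal{G}\leqslant-k$. If $H\cdot C\geqslant 1$, then Lemma~\ref{lemma:vanishing} gives $h^1(-K_X)\geqslant\max(0,\tau-1)$, which is enough.

Otherwise $H\cdot C=\frac12$ and $\tau=2k$. Then $C$ passes through a point where $H$ is not Cartier, that is, through one of the two points over the vertex. At this point the map $\OO_X(-K_X)^{\otimes 2}\to\OO_X(-2K_X)$ is not surjective. So $\deg\mathcal{G}\leqslant-k-\frac12$, and $h^1(-K_X)\geqslant k-\frac12$ as required.
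\end{proof}

Assume that $q(o)\ne 0$. Then $\gamma=0$, so $\EE$ has three linearly independent sections $s_1,s_2,s_3$. The system $|-K_X-H|$ is empty, because
$$
(-K_X-H)\cdot(-K_X-tH)\cdot H=-t<0.
$$
Also $s_1\wedge s_2\wedge s_3\in H^0(\OO_S(-2))=0$. As in the proof of Proposition~\ref{proposition:large}, we get $s_i\wedge s_j=g_{ij}e$ with three linearly independent forms $g_{ij}\in H^0(\OO_S(c))$. So $c\geqslant 2$. But $q(e)$ is a nonzero form of degree $2-2c$, which is impossible.

Thus $q(o)=0$. By Lemmas~\ref{lemma:gamma} and \ref{lemma:cone-sections}, there is a pencil $P=\langle s,s'\rangle\subset H^0(-K_X)$. The adjugate $Q$ vanishes to order $2$ at $o$. So its values on $P$ are regular sections of $\omega^{-2}$ on the blow up of $S$ at $o$, and hence on $\PP^2$. Therefore Lemma~\ref{lemma:embedding} and \eqref{equation:Jacobi} apply to $P$.

By \eqref{equation:Gram}, the section $Q(s)Q(s')-Q(s,s')^2$ of $\omega_S^{-4}$ vanishes to order at least $6$ at $o$. On the blow up it vanishes to order at least $6-4=2$ along $E$, which is the proper transform of $\Lambda$. By \eqref{equation:Jacobi}, the quartic $R_P$ contains $2\Lambda$. This contradicts Lemma~\ref{lemma:general}(b) and proves Proposition~\ref{proposition:cone}.

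By Propositions~\ref{proposition:bases}, \ref{proposition:large}, \ref{proposition:plane} and \ref{proposition:cone}, no link over a point starts on a model. Theorem~\ref{theorem:main} and Corollary~\ref{corollary:threshold} now follow from Lemma~\ref{lemma:links} by induction on the number of links.

\begin{thebibliography}{99}

\bibitem{Be00}
A.\,Beauville, \emph{Determinantal hypersurfaces}\\
Michigan Mathematical Journal \textbf{48} (2000), 39--64

\bibitem{BCZ}
G.\,Brown, A.\,Corti, F.\,Zucconi, \emph{Birational geometry of 3-fold Mori fibre spaces}\\
The Fano Conference, Torino (2004), 235--275; arXiv:math/0307301

\bibitem{Ca81}
F.\,Catanese, \emph{Babbage's conjecture, contact of surfaces, symmetric determinantal varieties and applications}\\
Inventiones Mathematicae \textbf{63} (1981), 433--465

\bibitem{Ch07}
I.\,Cheltsov, \emph{Elliptic structures on weighted three-dimensional Fano hypersurfaces}\\
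Izvestiya: Mathematics \textbf{71} (2007), 765--862

\bibitem{Co95}
A.\,Corti, \emph{Factoring birational maps of threefolds after Sarkisov}\\
Journal of Algebraic Geometry \textbf{4} (1995), 223--254

\bibitem{JPR}
P.\,Jahnke, T.\,Peternell, I.\,Radloff, \emph{Threefolds with big and nef anticanonical bundles II}\\
Central European Journal of Mathematics \textbf{9} (2011), 449--488

\bibitem{MP08}
S.\,Mori, Yu.\,Prokhorov, \emph{On $\mathbb{Q}$-conic bundles}\\
Publications of the Research Institute for Mathematical Sciences \textbf{44} (2008), 315--369

\bibitem{Pr18}
Yu.\,Prokhorov, \emph{The rationality problem for conic bundles}\\
Russian Mathematical Surveys \textbf{73} (2018), 375--456

\bibitem{PS26}
Yu.\,Prokhorov, V.\,Shokurov, \emph{Tetragonal conic bundles}\\
arXiv:2611.09365 (2026)

\bibitem{Pu98}
A.\,Pukhlikov, \emph{Birational automorphisms of algebraic threefolds with a pencil of del Pezzo surfaces}\\
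Izvestiya: Mathematics \textbf{62} (1998), 115--155

\bibitem{Sa81}
V.\,Sarkisov, \emph{Birational automorphisms of conic bundles}\\
Mathematics of the USSR-Izvestiya \textbf{17} (1981), 177--202

\end{thebibliography}
\end{document}
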